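# Ergodicity and exceptional minimal sets in codimension one: the conjectures of Ghys, Sullivan and Hector

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a transversely $C^2$ codimension-one foliation of a closed manifold. We prove that it is Lebesgue ergodic if all its leaves are dense, that every exceptional minimal set has measure zero, and that the complement of such a set has finitely many components. The corresponding statements follow for all finitely generated groups of $C^2$ circle diffeomorphisms.

## 1. Introduction

A subset of a foliated manifold is *saturated* if it is a union of leaves. A saturated set is *null* if it meets every transversal in a set of Lebesgue measure zero. In codimension one, an *exceptional minimal set* is a nonempty closed saturated set that is transversely a Cantor set and in which every leaf is dense.

**Theorem 1.** *Let $\mathcal F$ be a codimension-one foliation of a closed manifold $M$, transversely of class $C^{1+\mathrm{Lip}}$ (for instance $C^2$).*

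* **(a)** *If every leaf is dense, then every measurable saturated set is null or has null complement.*
* **(b)** *Every exceptional minimal set is null.*
* **(c)** *The complement of every exceptional minimal set has finitely many components.*

**Corollary 2.** *Let $\Gamma$ be a finitely generated group of $C^{1+\mathrm{Lip}}$ circle diffeomorphisms. If $\Gamma$ acts minimally, the action is Lebesgue ergodic. If $\Gamma$ has a minimal invariant Cantor set, that set has measure zero and its complementary intervals form finitely many orbits.*

To obtain the corollary, write $\Gamma$ as a quotient of a closed surface group and apply Theorem 1 to the suspension.

### Previous results

Statements (a)–(c) are conjectures of Ghys, Sullivan and Hector dating from the 1970s and 1980s; see [6, Questions 1.1–1.4], [1, §1] and [9, §3.5]. For circle actions, (a) and (b) are still listed as open in the 2026 paper [3]. The best earlier results known to me are the following.

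* Katok and Herman [8] proved (a) for a single diffeomorphism.
* Sullivan's expansion method [11] treats expanding actions. Navas and Hurder developed it further; see [5, §§1–2].
* Cantwell and Conlon [2] proved (b) for Markov minimal sets.
* Deroin, Kleptsyn and Navas [5] proved (a) and (b) for $C^2$ groups with their properties $(\star)$ and $(\Lambda\star)$. These require every non-expandable point of the minimal set to be, on each side, an isolated fixed point of some element. Czudek [3] verified these properties for all $C^2$ actions of Thompson's group $T$.
* For groups of *real-analytic* diffeomorphisms, (b) and (c) were proved in [6]. In that setting (a) was known for non-locally-discrete groups [10], free groups [6], groups with infinitely many ends [1], and one-ended finitely presented groups of bounded torsion [7].

Thus (a) was open even for analytic groups, and (b) and (c) were open even for $C^\infty$ groups. Theorem 1 assumes no expansion, analyticity or algebraic structure. We neither use nor prove property $(\star)$.

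### Method

The motivation is a result of Tserunyan and Tucker-Drob [12, §6]. They bound the total Radon–Nikodym weight of backward geodesics in a measured tree, with no expansion hypothesis. Their argument attaches two "horns" to each point, keeps one of them disjoint from the horns already used, and applies mass transport. For Lebesgue measure the Radon–Nikodym cocycle is the derivative, so this weight is exactly the sum that controls distortion.

Our orbit graphs need not be trees, so their theorem does not apply directly. We arrange the images of a small interval into a first-entry tree. Each point then carries two "horns", loosely resembling theirs, namely the two sides of the first interval containing it. Along a branch of the tree, the shorter horns have bounded overlap at each scale.

We measure the density of an invariant set in the Poincaré metric of the interval, a standard device in one-dimensional dynamics [4]. The error at each step is then charged only to the shorter horn. To sum over scales, we show that the error is, to first order, bilinear in the invariant set and in the nonlinearity of the generators. Both factors satisfy square-function estimates.

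## 2. Reduction to finitely many interval maps

We write $|\cdot|$ for Lebesgue measure and $\|\cdot\|$ for the norm of $L^2(\mathbb R)$.

Choose finitely many foliation charts $V_i\cong \mathbb D\times(-3,3)$, with $\mathbb D$ an open disc, such that the boxes $V_i^0\cong\frac12\mathbb D\times(-1,1)$ cover $M$. Translate the transverse coordinates $\pi_i:V_i\to\mathbb R$ so that their ranges are disjoint. Let $X_0\subset X$ be the unions of the translated copies of $(-1,1)$ and of $(-2,2)$. Each point of $X$ labels a plaque. For a saturated set $A$, let $\operatorname{tr}A\subset X$ be the set of labels of plaques in $A$.

Cover each $\overline{V_i^0}\cap\overline{V_j^0}$ by finitely many small compact sets $Y$. Each has a connected open neighbourhood $Y'$ on which $\pi_j=g\circ\pi_i$. Here $g$ is a diffeomorphism from the interval $X_g=\pi_i(Y')\subset X$ into $X$, and $\log|g'|$ is Lipschitz. Put $K_g=\pi_i(Y)$, a compact subset of $X_g$. This gives a finite family $S$ of maps with three properties.

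**(F1)** For $x\in X_g$, the points $x$ and $g(x)$ label plaques of the same leaf.

**(F2)** If $x,p\in X_0$ label plaques of the same leaf, there is a *route* from $x$ to $p$. This means a sequence $x=x_0,\dots,x_n=p$ with $x_j\in K_{g_j}$ and $x_{j+1}=g_j(x_j)$, where $g_j\in S$.

**(F3)** There is $C_0$ such that $|\operatorname{tr}A|\le C_0|X_0\cap\operatorname{tr}A|$ for every measurable saturated $A$.

For (F2), cut a path in the leaf into arcs, each lying in one box $V_i^0$. For (F3), cover $\overline X$ by finitely many intervals that are sent into $X_0$ by bi-Lipschitz transition maps.

An *invariant function* is a bounded measurable $f:\mathbb R\to[0,\infty)$ that vanishes outside $X$ and satisfies $f\circ g=f$ on $X_g$ for all $g\in S$. Put $N_g=(\log|g'|)'$ on $X_g$, and $N_g=0$ elsewhere. Then $N_g\in L^\infty\cap L^2$.

Constants $C$ and those implicit in $O(\cdot)$ depend only on these data and on two bump functions fixed below. Fix $\varepsilon_0\le1/24$ such that the $4\varepsilon_0$-neighbourhood of each $K_g$ lies in $X_g$. We will decrease $\varepsilon_0$ once, in Lemma 7.

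We use the following *covering fact*: a cover of a compact subset of $\mathbb R$ by open intervals has a finite subcover of multiplicity at most two.

## 3. Ordered sequences of intervals

A *marked interval* is a pair $\tau=(T,z)$ with $z\in T=(c,d)\subset X$. Its *scale* and *window* are
$$s=\min(z-c,\,d-z),\qquad W=[z-s/2,\,z+s/2].$$
A finite sequence $\tau_j=(T_j,z_j)$ is *ordered* if
$$z_j\notin T_i\qquad\text{whenever } i<j.$$
Subsequences of ordered sequences are ordered. Objects attached to $\tau_j$ carry the index $j$.

**Lemma 3.** *If $(\tau_j)$ is ordered and all $|T_j|<\varepsilon$, then $\sum_j s_j|T_j|\le C\varepsilon$.*

*Proof.* Fix $\rho>0$. Consider the indices with $\rho<|T_j|\le2\rho$ and $s_j=d_j-z_j$, and put $Q_j=(z_j,d_j)$. Suppose $x\in Q_i\cap Q_j$ with $i<j$. Then $z_j<d_i$, so $z_j\le c_i<z_i-\rho/2$. Every $j$ with $x\in Q_j$ has $z_j\in(x-\rho,x)$, so there are at most two such $j$.

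The indices with $s_j=z_j-c_j$ are treated symmetrically. Hence the sum of the $s_j$ with $\rho<|T_j|\le2\rho$ is at most $4|X|$. Multiply by $2\rho$ and sum over $\rho=2^{-k}\varepsilon$, $k\ge1$. ∎

For $N\in L^2(T)$, an endpoint $x\in\{c,d\}$ and $y\in T$, define
$$a_x(y)=\frac1{(y-x)^2}\int_x^y(\xi-x)N(\xi)\,d\xi,\qquad a=a_c-a_d.\tag{1}$$
The number $2a_x(y)$ is a weighted mean of $N$ between $x$ and $y$. In particular, adding a constant to $N$ does not change $a$. We write $a^j$ for the function $a$ attached to $\tau_j$.

**Lemma 4.** *If $(\tau_j)$ is ordered and $N\in L^2(\mathbb R)$, then $\sum_j s_j\,a^j(z_j)^2\le2\|N\|^2$.*

*Proof.* Let $h_j$ be the tent function that vanishes outside $T_j$, equals $1$ at $z_j$, and is affine on $[c_j,z_j]$ and on $[z_j,d_j]$. Put $\chi_j=(h_j^2)'$. Then
$$\langle N,\chi_j\rangle=2a^j(z_j),\qquad \|\chi_j\|^2=\frac43\Big(\frac1{z_j-c_j}+\frac1{d_j-z_j}\Big)\le\frac8{3s_j}.$$
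The function $\chi_j$ is Lipschitz and nondecreasing on each component of $\mathbb R\setminus\{z_j\}$. If $i<j$, then $T_i$ lies in one of these components, so
$$\langle\chi_i,\chi_j\rangle=-\int_{T_i}h_i^2\,\chi_j'\le0.$$

Put $\tilde\chi_j=\chi_j/\|\chi_j\|$ and $b_j=\langle N,\tilde\chi_j\rangle$. Summing over the indices with $b_j>0$, we get
$$\sum b_j^2=\Big\langle N,\sum b_j\tilde\chi_j\Big\rangle\le\|N\|\Big(\sum b_j^2\Big)^{1/2},$$
because the cross terms in $\|\sum b_j\tilde\chi_j\|^2$ are nonpositive. The same holds for the indices with $b_j<0$. Thus $\sum_j b_j^2\le2\|N\|^2$. Finally, $s_j\,a^j(z_j)^2\le\frac23b_j^2$. ∎

## 4. Dyadic estimates

The tools in this section are standard: the one-third trick, a dyadic form of the Dorronsoro–Jones square function, and a Bellman function estimate.

Call an interval *dyadic* if it is a standard dyadic interval of length at most $1$, or the translate of one by $1/3$. There are thus two grids. At length $2^{-k}$, the endpoints of the two grids are at least $2^{-k}/3$ apart. So every closed interval of length $\ell\le1/6$ lies in a dyadic interval with length in $(3\ell,6\ell]$.

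For each marked interval with $|T|<\varepsilon_0$, we can therefore choose dyadic intervals $I$ and $J$ with
$$[z-\tfrac s{24},z+\tfrac s{24}]\subset I\subset W,\qquad \tfrac s4<|I|\le\tfrac s2,$$
$$[z-4s,z+4s]\subset J,\qquad 24s<|J|\le48s.$$
In an ordered sequence, $|z_i-z_j|\ge s_i$ for $i<j$. This gives a multiplicity bound:

**(M)** In an ordered sequence, a given dyadic interval equals $I_j$ or $J_j$ for at most $C$ indices $j$.

Let $\mathcal D_k(I)$ be the set of the $2^k$ descendants of $I$ of generation $k$. Write $F_I$ for the mean of a function $F$ on $I$, and set
$$\Delta_IF=\sum_{I'\in\mathcal D_1(I)}(F_{I'}-F_I)\mathbf 1_{I'},\qquad e_k(F,I)^2=\sum_{I'\in\mathcal D_k(I)}\|\Delta_{I'}F\|^2.$$
Orthogonality within each grid gives, for every $k$,
$$\sum_Ie_k(F,I)^2\le2\|F\|^2,\qquad \sum_{I'\in\mathcal D_k(I)}|I'|(F_{I'}-F_I)^2=\sum_{l<k}e_l(F,I)^2.\tag{2}$$

**Lemma 5.**

*(i) For $N\in L^2$, put $H(I)=\sum_{k\ge0}2^{-k/2}e_k(N,I)$. Then $\sum_IH(I)^2\le C\|N\|^2$. Moreover, for every interval $Z\subset I$,*
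$$\Big|\int_Z(N-N_I)\Big|\le2|I|^{1/2}H(I).$$

*(ii) If $F\ge0$ is bounded and integrable and $\mu>0$, then*
$$\sum_{I:\,F_I\le\mu}\|\Delta_IF\|^2\le8\mu\int F.$$

*Proof.* (i) The first bound follows from (2) and Minkowski's inequality. For the second, expand $N-N_I=\sum_{I'}\Delta_{I'}N$ on $I$, where $I'$ runs over $I$ and its descendants. In each generation at most two terms have nonzero integral over $Z$. Each of these contributes at most $|I'|^{1/2}\|\Delta_{I'}N\|$.

(ii) Let $\Psi(x)=x^2$ on $[0,2\mu]$, and $\Psi(x)=4\mu x-4\mu^2$ for $x\ge2\mu$. This function is convex, and $0\le\Psi(x)\le4\mu x$. The quantity
$$\sum_{I'\in\mathcal D_1(I)}|I'|\Psi(F_{I'})-|I|\Psi(F_I)$$
is nonnegative. It equals $\|\Delta_IF\|^2$ when $F_I\le\mu$, since both children then have mean at most $2\mu$. Its sum over the first $k$ generations of one grid telescopes and is at most $4\mu\int F$. ∎

## 5. The bilinear estimate

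The *Poincaré coordinate* of $\tau=((c,d),z)$ is
$$t(y)=\log\frac{(y-c)(d-z)}{(d-y)(z-c)},\qquad t'(y)=\frac1{y-c}+\frac1{d-y}.$$
On $W$ we have $\frac2{3s}\le t'\le\frac4s$ and $|t''|\le\frac4{s^2}$.

Fix a smooth even function $\varphi\ge0$ supported in $[-\frac1{40},\frac1{40}]$, with $\varphi(0)>0$. Put $\Phi=\varphi\circ t$. Since $|t(z\pm s/24)|\ge\frac1{36}$, the support of $\Phi$ lies in $(z-s/24,z+s/24)$. Also $|\Phi^{(k)}|\le Cs^{-k}$ for $k=0,1,2$.

With $a$ as in (1), define
$$\hat a(y)=\int_z^ya,\qquad \psi_\tau[N]=(\Phi\hat a)'.$$
The function $\psi_\tau[N]$ depends linearly on $N$ and has integral zero. When $|T|<\varepsilon_0$, it is supported in $I$.

**Lemma 6.** *Let $(\tau_j)$ be ordered, with all $|T_j|<\varepsilon_0$. Let $\lambda>0$, and let $f\ge0$ be bounded and measurable with $\int_{W_j}f\le\lambda s_j$ for all $j$. Then, for every $N\in L^2(\mathbb R)$,*
$$\sum_j\Big|\int f\,\psi_{\tau_j}[N]\Big|\le C\lambda\|N\|.$$

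*Proof.* Write $\psi_j=\psi_{\tau_j}[N]$. We will prove, for every $k\ge0$, that
$$\sum_je_k(f,I_j)^2\le C2^k\lambda^2,\tag{3}$$
$$\sum_je_k(\psi_j,I_j)^2\le C(k+1)4^{-k}\|N\|^2.\tag{4}$$
These suffice. Indeed, $\psi_j$ has mean zero and is supported in $I_j$, so
$$\Big|\int f\psi_j\Big|\le\sum_ke_k(f,I_j)\,e_k(\psi_j,I_j).$$
By Cauchy–Schwarz in $j$, the total is at most $C\lambda\|N\|\sum_k2^{-k/2}\sqrt{k+1}$.

*Proof of (3).* Let $F=f\mathbf 1_{\bigcup I_j}$. Then $F_{I_j}\le4\lambda$ for every $j$. In each grid the maximal intervals among the $I_j$ are disjoint, so $\int F\le8\lambda|X|$. Every $I'\in\mathcal D_k(I_j)$ has $F_{I'}\le2^{k+2}\lambda$. Now apply Lemma 5(ii) and (M).

*Proof of (4).* Fix $j$ and drop it from the notation. Put
$$\alpha=s^{-1/2}H(J)+|a(z)|,\qquad G(y)=\int_z^y(N-N_J).$$
By Lemma 5(i), $|G|\le Cs\alpha$ on $J$, and $|N_I-N_J|\le C\alpha$.

Let $\tilde a_x$ be defined by (1) with $N-N_J$ in place of $N$, so that $a=\tilde a_c-\tilde a_d$. For an endpoint $x$ with $|x-z|=s$, integration by parts gives
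$$\tilde a_x(z)=-(z-x)^{-2}\int_x^zG=O(\alpha).$$
Since $|a(z)|\le\alpha$, the other endpoint also satisfies $\tilde a_x(z)=O(\alpha)$.

For either endpoint $x$ and $y\in W$, another integration by parts gives
$$\tilde a_x(y)=\frac{G(y)}{y-x}+r_x(y),\qquad r_x(y)=\frac{(z-x)^2\tilde a_x(z)-\int_z^yG}{(y-x)^2}.$$
On $W$ we have $|y-x|\ge|z-x|/2\ge s/2$. Hence $|r_x|\le C\alpha$ and $|r_x'|\le C\alpha/s$ there. It follows that $a=t'G+r_c-r_d$, that $|a|\le C\alpha$, and that $|\hat a|\le Cs\alpha$ on $W$. From
$$\psi=\Phi'\hat a+\Phi\cdot(r_c-r_d)+\Phi t'G$$
we obtain
$$|\psi(y)-\psi(y')|\le\frac Cs\big(\alpha|y-y'|+|G(y)-G(y')|\big)\qquad(y,y'\in W).$$

Let $I'\in\mathcal D_k(I)$. By Lemma 5(i), the oscillation of $G$ on $I'$ is at most
$$|I'|\big(|N_{I'}-N_I|+C\alpha\big)+2|I'|^{1/2}H(I').$$
Since $|I'|\le2^{-k}s$, we get
$$\|\Delta_{I'}\psi\|^2\le|I'|(\operatorname{osc}_{I'}\psi)^2\le C4^{-k}\big(|I'|\alpha^2+|I'|(N_{I'}-N_I)^2+H(I')^2\big).$$
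Sum over $I'$, use (2), and restore the index:
$$e_k(\psi_j,I_j)^2\le C4^{-k}\Big(s_j\,a^j(z_j)^2+H(J_j)^2+\sum_{l<k}e_l(N,I_j)^2+\sum_{I'\in\mathcal D_k(I_j)}H(I')^2\Big).$$
Now sum over $j$. Lemma 4 bounds the first term. The other three are bounded by (M), (2) and Lemma 5(i). This proves (4). ∎

## 6. Transport of densities

Fix a smooth even function $\zeta:\mathbb R\to[0,1]$ that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. For an invariant function $f$ and a marked interval $\tau$, define two local densities:
$$v(\tau)=\int_T f\,\Phi\,t',\qquad w(\tau)=\frac1s\int f(y)\,\zeta\Big(\frac{y-z}s\Big)dy.$$
The second is needed only for Theorem 1(c). Since $\varphi(0)>0$, there is a fixed $\delta\in(0,\frac14]$ such that
$$\frac1{Cs}\int_{z-\delta s}^{z+\delta s}f\le v(\tau)\le\frac Cs\int_Wf.\tag{5}$$

Let $\varepsilon\le\varepsilon_0$. A pair $(\tau,g)$ with $g\in S$ is an *$\varepsilon$-step* if $|T|<\varepsilon$ and $T$ lies in the $\varepsilon$-neighbourhood of $K_g$. We then write $g\tau=(g(T),g(z))$.

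An *$\varepsilon$-chain* is an **ordered** sequence $\tau_0,\dots,\tau_n$ such that, for $j<n$, we have $\tau_{j+1}=g_j\tau_j$ for an $\varepsilon$-step $(\tau_j,g_j)$.

**Lemma 7.** *If $\varepsilon_0$ is small enough, then every $\varepsilon_0$-step $(\tau,g)$ and every invariant function $f$ satisfy*
$$\Big|v(g\tau)-v(\tau)-\int f\,\psi_\tau[N_g]\Big|\le C|T|\int_Wf,\tag{6}$$
$$\big|\sqrt{v(g\tau)}-\sqrt{v(\tau)}\big|+\big|\sqrt{w(g\tau)}-\sqrt{w(\tau)}\big|\le Cs\sqrt{f_J}.\tag{7}$$

*Proof.* Take $N=N_g$ in (1). Put
$$L(x,y)=\log\Big|\frac{g(y)-g(x)}{y-x}\Big|,\qquad E(y)=L(c,y)-L(d,y)-L(c,z)+L(d,z).$$
The Poincaré coordinate of $g\tau$ at $g(y)$ is $\pm(t(y)+E(y))$, with the sign of $g'$.

Let $x\in\{c,d\}$, and let $m$ be the mean of $g'(\xi)/g'(y)$ over $\xi$ between $x$ and $y$. Then $\partial_yL(x,y)=(m^{-1}-1)/(y-x)$. Since $g'(\xi)/g'(y)=\exp\int_y^\xi N$, we have
$$m=1-(y-x)a_x(y)+O((y-x)^2).$$
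Therefore $\partial_yL(x,y)=a_x(y)+O(|T|)$. As $E(z)=0$, on $W$ we have
$$E'=a+O(|T|)=O(1),\qquad E=\hat a+O(s|T|)=O(s).$$

The function $t+E$ is increasing. For small $\varepsilon_0$ it exceeds $1/40$ at $z+s/24$ and is less than $-1/40$ at $z-s/24$. So $\varphi(t+E)$ is supported in $W$. By invariance of $f$ and a change of variables,
$$v(g\tau)-v(\tau)=\int_Wf\cdot\big[\varphi(t+E)(t'+E')-\varphi(t)t'\big].$$
By Taylor's formula, the bracket equals
$$\varphi'(t)t'E+\varphi(t)E'+O(s)=\psi_\tau[N]+O(|T|).$$
This proves (6).

A nonnegative smooth function of compact support satisfies Glaeser's inequality $|\varphi'|\le C\sqrt\varphi$. So the bracket is also $O(\sqrt\Phi+s)$. Put $b=s\sqrt{f_J}$. Cauchy–Schwarz gives
$$|v(g\tau)-v(\tau)|\le C\big(b\sqrt{v(\tau)}+b^2\big).$$
If $\sqrt{v(\tau)}> b$, divide by $\sqrt{v(\tau)}$. Otherwise both $v(\tau)$ and $v(g\tau)$ are $O(b^2)$. In either case we get the bound for $v$ in (7).

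The scale of $g\tau$ is $\tilde s=|g'(z)|\,s\,(1+O(s))$. For $|y-z|\le4s$, put $\xi=(y-z)/s$. Then
$$\frac{g(y)-g(z)}{\tilde s}=\pm\xi+O(s),\qquad \frac{|g'(y)|}{\tilde s}=\frac{1+O(s)}s.$$
So, for small $\varepsilon_0$, the difference $w(g\tau)-w(\tau)$ is the integral over $[z-4s,z+4s]$ of $f$ times a function that is $O(\sqrt{\zeta(\xi)}+s)$. The same argument now gives the bound for $w$. ∎

The next proposition is the central estimate. Its bound is independent of the length of the chain and linear in $\lambda$.

**Proposition 8.** *For every $\theta>0$ there is $\varepsilon\in(0,\varepsilon_0]$ with the following property. For every $\varepsilon$-chain, every invariant function $f$ and every $\lambda>0$,*
$$\sum_{j<n:\ \int_{W_j}f\le\lambda s_j}|v(\tau_{j+1})-v(\tau_j)|\le\theta\lambda.$$

*Proof.* Given $\sigma>0$, write $N_g=N_g^1+N_g^2$, where $N_g^1$ is smooth with compact support and $\|N_g^2\|\le\sigma$. Let $L_\sigma$ be a common Lipschitz constant for the $N_g^1$.

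By (1), $|\psi_\tau[N_g^1]|\le CL_\sigma|T|$. By Lemma 3, these terms and the errors in (6) contribute at most
$$C(1+L_\sigma)\lambda\sum_{j<n}s_j|T_j|\le C(1+L_\sigma)\varepsilon\lambda.$$

For each $g\in S$, apply Lemma 6 to $N_g^2$ and to the subsequence of indices in the sum that have $g_j=g$. These terms contribute at most $C\sigma\lambda$ in total. Choose $\sigma$ small, and then $\varepsilon$ small. ∎

For Theorem 1(c) we also need to transport large densities.

**Proposition 9.** *There are $\kappa,\lambda_0>0$ and $\varepsilon\in(0,\varepsilon_0]$ with the following property. Let $f$ be an invariant function with $\int f\le1$, and put $u=\max(v,\kappa w)$. If $\lambda\ge\lambda_0$ and an $\varepsilon$-chain has $u(\tau_0)\ge4\lambda$, then $u(\tau_n)\ge\lambda$.*

*Proof.* We first choose the constants. Fix $k_0$ with $48\cdot2^{-k_0}\le\delta$. For an $\varepsilon_0$-step $(\tau,g)$, let $J'\in\mathcal D_{k_0}(J)$ contain $z$. By (5), there is a constant $K\ge1$ such that
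$$v(\tau)\le4\lambda\ \Longrightarrow\ f_{J'}\le K\lambda/2.$$
By (7) and the bound $w(\tau)\le48f_J$, there is a constant $\kappa>0$ such that
$$f_J\le K\lambda\ \Longrightarrow\ \kappa w(\tau)\le\lambda\ \text{ and }\ \kappa w(g\tau)\le\lambda.$$
Take $\varepsilon$ from Proposition 8 with $\theta=1/(48K)$.

Suppose that $\lambda\ge1$, $u(\tau_0)\ge4\lambda$ and $u(\tau_n)<\lambda$. Let $m$ be the last index with $u(\tau_m)\ge4\lambda$. Put
$$q_j=\sqrt{\max(u(\tau_j),\lambda)},\qquad D_j=f_{J_j}.$$
Then $q_m-q_n\ge\sqrt\lambda$, and $|q_{j+1}-q_j|\le Cs_j\sqrt{D_j}$ by (7). Since $s_mD_m\le\int f\le1$, the step $j=m$ contributes at most $C$. For $m<j<n$ we have $v(\tau_j)<4\lambda$. We divide these indices into two classes.

*Indices with $D_j\le K\lambda$.* Here $\int_{W_j}f\le48K\lambda s_j$. By the choice of $\kappa$,
$$|q_{j+1}-q_j|\le\frac{|v(\tau_{j+1})-v(\tau_j)|}{2\sqrt\lambda}.$$
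By Proposition 8, these indices contribute at most $\sqrt\lambda/2$.

*Indices with $D_j>K\lambda$.* Let $\mu=2^iK\lambda$ with $i\ge0$, and consider those with $\mu<D_j\le2\mu$. Since $f_{J'_j}\le\mu/2$, identity (2) gives
$$s_j\mu^2\le C|J_j'|(f_{J_j'}-D_j)^2\le C\sum_{l<k_0}e_l(f,J_j)^2.$$
The mean of $f$ on every dyadic interval occurring on the right is at most $2^{k_0}\mu$. Lemma 5(ii) and (M) give $\sum s_j\le C/\mu$, and hence $\sum s_j\sqrt{D_j}\le C/\sqrt\mu$. Summing over $i$, this class contributes at most $C$.

Altogether $\sqrt\lambda\le\sqrt\lambda/2+C$, which is false for large $\lambda$. ∎

## 7. The first-entry tree

**Lemma 10.** *Let $\varepsilon\le\varepsilon_0$. Let $T\subset X$ be an open interval of length less than $\varepsilon$ that contains the starting point of a route to $p$. Then there is an open set $U$ with $T\subset U\subset X$, and for each $y\in U$ a marked interval $\tau(y)=(T(y),y)$ with $T(y)\subset U$ and scale $s(y)$, such that:*

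1. *either $p\in U$, or $U$ contains an open interval of length $\varepsilon$;*
2. *each $\tau(y)$ is the last term of an $\varepsilon$-chain whose first interval is $T$ and whose terms all have the form $\tau(y')$;*
3. *if $|y'-y|\le s(y)/2$, then $s(y')\le\frac32s(y)$.*

*Proof.* Let $x_0,\dots,x_n=p$ be the route, with maps $g_j$. We build a finite list of open intervals, starting with the single entry $T$.

At stage $j<n$, the union of the list contains $x_j$. Let $Z$ be the component of that union containing $x_j$. If $|Z|\ge\varepsilon$, stop. Otherwise $Z$ lies in the $\varepsilon$-neighbourhood of $K_{g_j}$. Append the $g_j$-images of all current entries contained in $Z$, in the order in which those entries are listed. The union now contains $x_{j+1}$.

Let $U$ be the final union, and let $T(y)$ be the first entry containing $y$. Property 1 holds by construction.

Suppose the entry $T(y)$ was appended as the $g$-image of an entry $T'$. Then $T'$ is the first entry containing $g^{-1}(y)$. Indeed, an earlier such entry would lie in the same component $Z$, so its image would precede $T(y)$ and contain $y$. Thus $\tau(y)=g\,\tau(g^{-1}y)$.

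Repeating this leads back to the initial entry $T$. Read forwards, the resulting sequence $\tau(z_j)$ has strictly increasing positions in the list. It is ordered, because $z_j$ lies in no entry preceding $T(z_j)$. This proves property 2.

For property 3, note that $y'\in T(y)$. If the entries $T(y')$ and $T(y)$ coincide, then $s(y')\le s(y)+|y-y'|$. Otherwise $T(y')$ is earlier and does not contain $y$, so $s(y')\le|y-y'|$. ∎

## 8. Proof of Theorem 1(a) and (b)

Let $O(p)$ be the set of starting points of routes to $p$. Its closure is a compact subset of $X$.

**Proposition 11.** *Let $B\subset X$ be measurable, with $\mathbf 1_B$ invariant. Suppose that $B$ has positive measure in every open subinterval of $X$, and that $p\in X$ satisfies*
$$\liminf_{r\to0}\frac{|B\cap(p-r,p+r)|}{r}>0.$$
*Then $|\overline{O(p)}\setminus B|=0$.*

*Proof.* Take $f=\mathbf 1_B$. By (5), there is a constant $C_1$ such that, for every marked interval, the interval $W^0=(z-\delta s,z+\delta s)$ satisfies
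$$|B\cap W^0|\le C_1v(\tau)|W^0|.\tag{8}$$
Take $\varepsilon$ from Proposition 8 with $\theta=1/(8C_1)$.

Let $T\subset X$ be any open interval of length less than $\varepsilon$ that meets $O(p)$. Apply Lemma 10, and put
$$\bar v=\sup_{y\in U}v(\tau(y)).$$
This is finite by (5). Write $W(y)$ and $W^0(y)$ for the intervals attached to $\tau(y)$.

*Lower bound for $\bar v$.* The intervals $W^0(y)$ cover $U$. By (8), the covering fact and inner regularity, $|B\cap U|\le2C_1\bar v|X|$. By compactness, the measure of $B$ in subintervals of $X$ of length $\varepsilon$ is bounded below by a positive constant. This bounds $\bar v$ below if $U$ contains such an interval.

Otherwise $p\in U$. Then (8) for $\tau(p)$ bounds $\bar v$ below, because $\inf_{0<r\le1}|B\cap(p-r,p+r)|/r>0$. In both cases $\bar v\ge b$ for a constant $b>0$ independent of $T$.

*Upper bound for $\bar v$.* Fix $y\in U$. The intervals $W^0(y')$ with $y'\in W(y)$ cover $W(y)$. By property 3 and $\delta\le\frac14$, they lie in $[y-s(y),y+s(y)]$. So (8) and the covering fact give
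$$|B\cap W(y)|\le4C_1\bar v\,s(y).$$
Hence, with $\lambda=4C_1\bar v$, every step of every chain in property 2 is counted in Proposition 8. This gives
$$v(\tau(y))\le\sup_{z\in T}v(T,z)+\bar v/2.$$
Taking the supremum over $y$, we conclude that
$$\sup_{z\in T}v(T,z)\ge\bar v/2\ge b/2.\tag{9}$$

*Conclusion.* Suppose that $\overline{O(p)}\setminus B$ has positive measure, and let $\eta>0$. By the Lebesgue density theorem, there are $r_0\in(0,\varepsilon)$ and a set $Z\subset\overline{O(p)}$ of positive measure such that
$$|B\cap[x-r,x+r]|\le\eta r\qquad(x\in Z,\ 0<r\le r_0).$$
Choose $c<x<d$ in $Z$, in one component of $X$, with $d-c<r_0$. The interval $T=(c,d)$ contains $x$, so it meets $O(p)$.

For any $z\in T$, the window $W$ lies within distance $2s\le r_0$ of $c$ or of $d$. By (5), $v(T,z)\le C\eta$. For small $\eta$ this contradicts (9). ∎

**Proof of (a).** Let $B$ be the trace of a non-null measurable saturated set, and let $p\in X_0$ be a density point of $B$. The leaf through $p$ is dense. Holonomy maps are $C^1$ diffeomorphisms, so $B$ has positive measure in every open subinterval of $X$. By (F2), $\overline{O(p)}\supset X_0$. Proposition 11 gives $|X_0\setminus B|=0$, so the saturated set has null complement. ∎

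**Proof of (b).** Let $\Lambda$ be an exceptional minimal set. The set $B=X\setminus\operatorname{tr}\Lambda$ is open and dense in $X$. Choose a component $P$ of $X_0\setminus\operatorname{tr}\Lambda$ with an endpoint $p\in X_0\cap\operatorname{tr}\Lambda$. Then $B$ has positive lower density at $p$. The leaf through $p$ is dense in $\Lambda$, so (F2) gives
$$\overline{O(p)}\supset X_0\cap\operatorname{tr}\Lambda.\tag{10}$$
By Proposition 11, $\Lambda$ is null. ∎

## 9. Proof of Theorem 1(c)

Keep $\Lambda$, $P$ and $p$ as in the proof of (b). Take $\kappa,\lambda_0,\varepsilon$ from Proposition 9. Decrease $\varepsilon$ so that $\varepsilon\le|P|$; the proposition remains true.

**Lemma 12.** *There is $\beta>0$ with the following property. Let $f$ be an invariant function with $\int f\le1$ and $f=0$ on $P$. Let $T=(c,d)\subset X$ have length less than $\varepsilon$, and suppose that*
$$\int_{x-r}^{x+r}f\ge\beta r\qquad\text{for }x\in\{c,d\}\text{ and all }0<r\le d-c.$$
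*Then $T$ does not meet $O(p)$.*

*Proof.* Put $\beta=4\lambda/\kappa$, where $\lambda\ge\lambda_0$ is chosen below. For $z\in T$, the interval $[z-2s,z+2s]$ contains the $s$-neighbourhood of an endpoint of $T$. Hence $w(T,z)\ge\beta$ and $u(T,z)\ge4\lambda$.

Suppose that $T$ meets $O(p)$, and apply Lemma 10. By Proposition 9, every $y\in U$ satisfies
$$\lambda\le u(\tau(y))\le\frac C{s(y)}\int_{y-4s(y)}^{y+4s(y)}f.\tag{11}$$
The Hardy–Littlewood weak-type inequality gives $|U|\le C/\lambda$. Fix $\lambda$ so large that this bound is less than $\varepsilon$. Then $p\in U$ by property 1.

The component $Z$ of $U$ containing $p$ is shorter than $P$, so it has an endpoint $q\in P$. For $y\in Z$ we have $T(y)\subset Z$, and hence $s(y)\le|y-q|$. When $y$ is close to $q$, the integral in (11) is therefore taken over a subset of $P$, and it vanishes. This is a contradiction. ∎

Suppose now that $M\setminus\Lambda$ has infinitely many components. Discard the one containing the plaques labelled by $P$, and call the others $\Omega_1,\Omega_2,\dots$. They are open and saturated, so the sets $A_n=\operatorname{tr}\Omega_n$ are nonempty, open and pairwise disjoint. The functions
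$$f_n=\mathbf 1_{A_n}/|A_n|$$
are invariant, vanish on $P$, and have integral $1$. By (F3), $\int_{X_0}f_n\ge1/C_0$.

The set $F=(X_0\cap\operatorname{tr}\Lambda)\cup\partial X_0$ is compact, and it has measure zero by (b). Write $F^\rho$ for its $\rho$-neighbourhood. Choose $\rho\in(0,\varepsilon)$ with
$$2\beta|F^{2\rho}|<1/C_0.$$
Each $A_n\cap X_0$ is a union of components of $X_0\setminus F$, and only finitely many such components have length at least $\rho$. Thus $A_n\cap X_0\subset F^\rho$ for all large $n$.

We claim that for each such $n$ there is $x_n\in A_n\cap X_0$ with
$$\int_{x_n-r}^{x_n+r}f_n\ge2\beta r\qquad\text{for all }0<r\le\rho.$$
Otherwise $A_n\cap X_0$ is covered by open intervals inside $F^{2\rho}$ on which $f_n$ has mean less than $\beta$. The covering fact and inner regularity then give
$$\int_{X_0}f_n\le2\beta|F^{2\rho}|<1/C_0,$$
which is false. This proves the claim.

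Choose two of these points, $x_m<x_n$, in the same component of $X_0$ and at distance less than $\rho$. They label plaques in different components of $M\setminus\Lambda$, so $(x_m,x_n)$ meets $\operatorname{tr}\Lambda$. By (10), it meets $O(p)$. This contradicts Lemma 12 applied to $f=(f_m+f_n)/2$, and completes the proof of Theorem 1. ∎
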